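# Maximum Clique in segment intersection graphs has approximation threshold $n^{\Theta(1/\log\log n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ segments in the plane, we want a largest subset of pairwise intersecting segments. We prove that this problem is NP-hard to approximate within any constant factor, even for unit segments. Under the Exponential-Time Hypothesis (ETH), it has no polynomial-time $n^{c/\log\log n}$-approximation for some $c>0$. We also give a polynomial-time $n^{O(1/\log\log n)}$-approximation for arbitrary segments. Under ETH, this determines the best possible ratio up to the constant in the exponent.

## 1. Introduction

Segments are closed and are given by rational endpoints. A *clique* is a set of pairwise intersecting segments. Logarithms are in base 2.

### Previous results

Kratochvíl and Nešetřil [KN] asked in 1990 for the complexity of Maximum Clique in segment graphs. Cabello, Cardinal and Langerman [CCL] proved that it is NP-hard, even for rays. Their reduction uses long subdivisions of planar graphs and gives no constant approximation gap. They record $n^\varepsilon$, for each fixed $\varepsilon>0$, as the best known ratio, obtained by the technique of Fox and Pach [FP].

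APX-hardness is known for other objects, such as ellipses [AW] and grounded strings with one bend [KMMN]. For segments, to my knowledge, the whole range between a polynomial-time approximation scheme (PTAS) and $n^\varepsilon$ has remained open.

### New results

**Theorem 1.**

- (a) Maximum Clique for unit segments is NP-hard to approximate within any constant factor.
- (b) There is $c>0$ such that, unless ETH fails, it has no polynomial-time $n^{c/\log\log n}$-approximation.
- (c) Maximum Clique for rays has no PTAS unless P = NP.

All three statements hold with the geometric representation given.

**Theorem 2.** Maximum Clique for arbitrary segments has a deterministic polynomial-time $n^{O(1/\log\log n)}$-approximation.

### Method

We use the idea of Bonnet, Dumas and Duron [BDD]: enter a restricted graph class by an even subdivision, then amplify the remaining gap by a lexicographic power of polynomially large exponent. They obtained $n^{\Omega(1/(\log\log n)^2)}$-hardness for Independent Set on graphs of bounded twin-width.

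Two further ingredients are needed here. The first is a representation of complements of suitable non-planar subdivisions by segments whose endpoints are arbitrarily close to two parallel lines. Such representations can be substituted into one another, which realizes lexicographic powers.

The second replaces the logarithmic subdivisions of [BDD] by subdivisions of constant length. This saves a factor $\log\log n$ in the exponent. Call a graph on a linearly ordered vertex set *$q$-monotone* if there are strictly increasing partial maps $f_1,\dots,f_q$, without fixed points, such that its edges are exactly the pairs $\{v,f_t(v)\}$.

**Theorem 3.** There are constants $q$ and $\gamma_0>0$ and a polynomial-time reduction with the following property. It maps a 3-CNF formula to a $q$-monotone graph $G$, given with its maps, and an integer $T\ge\gamma_0|V(G)|$. If the formula is satisfiable, then $\alpha(G)=T$. Otherwise $\alpha(G)\le(1-\gamma_0)T$.

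Section 2 derives Theorem 1 from Theorem 3. Section 3 proves Theorem 3. Section 4 proves Theorem 2 and is independent of the other two.

## 2. The geometric reduction

### 2.1 An even subdivision

Let $G$ be $q$-monotone. We first spread its maps over $q$ layers, as in Kannan's "unraveling" (see [DSW]). Replace each vertex $v$ by the path
$$u^-_{1,v},\ u^+_{1,v},\ w^+_{1,v},\ w^-_{1,v},\ u^-_{2,v},\ \dots,\ u^-_{q,v},\ u^+_{q,v},\ w^+_{q,v}$$
on $4q-1$ vertices. Whenever $f_t(v)$ is defined, add the edge $u^-_{t,v}w^+_{t,f_t(v)}$.

Order the indices $(t,v)$ lexicographically. There are three kinds of edges between $u$-vertices and $w$-vertices, and each kind is an increasing matching of indices:

- *plus-links* $u^+_{t,v}w^+_{t,v}$;
- *minus-links* $u^-_{t+1,v}w^-_{t,v}$;
- *cross edges* $u^-_{t,v}w^+_{t,f_t(v)}$.

Each path has a unique independent set of size $2q$, namely its odd positions. All cross edges attach at odd positions, and the even positions form an independent set of size $2q-1$. The new graph therefore has independence number $\alpha(G)+(2q-1)|V(G)|$.

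Subdivide each link six times and each cross edge twice, and call the result $H$. Subdividing an edge twice increases the independence number by exactly one [Po]. Hence
$$\alpha(H)=\alpha(G)+T_0 \tag{1}$$
for an explicitly known $T_0=O(q|V(G)|)$.

### 2.2 A junction for rays

A *configuration* is a finite set of lines and rays whose supporting lines are distinct and non-vertical, and in which no ray origin lies on another supporting line. Its *events* are the $x$-coordinates of the ray origins and of the intersection points of supporting lines. Its *disjointness graph* joins two objects when they are disjoint. The *bit size* of a family of objects is the largest encoding length of a number describing it. Throughout, $\delta\le1/8$ is a power of two.

The next construction makes a ray miss one line by stopping it just before an envelope. A related device is used in [CCL].

**Lemma 4.** Let $\mathcal A,\mathcal B$ be configurations of lines and rightward rays with all events less than $3/4$, and let $m\ge2$. Let $A_i$ $(i\in I\subseteq[m])$ be full lines of $\mathcal A$ whose heights at $x=1$ increase with $i$. Let $B_i$ $(i\in I'\subseteq[m])$ be such lines of $\mathcal B$.

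In polynomial time one can construct a configuration by applying to each of $\mathcal A,\mathcal B$ an affine map preserving $x$, shortening each $A_i$ and $B_i$ to a leftward ray, and adding lines $L_i^-,L_i^+$ $(i\in[m])$, so that:

1. The disjoint pairs are the old ones within $\mathcal A$ and within $\mathcal B$, together with the pairs $L_i^-L_i^+$, $A_iL_i^-$ and $B_iL_i^+$.
2. All new events lie in $(1-\delta,1+\delta)$.
3. At $x=0$, the supporting lines appear from bottom to top as follows: $\mathcal B$ in its old order, then $L_1^-,L_1^+,\dots,L_m^-,L_m^+$, then $\mathcal A$ in its old order.

If the input has bit size $\beta$, the output has bit size $m^{O(1)}(\beta+\log(1/\delta))$.

*Proof.* Put $z=x-1$ and $a_i=-i/(2m)$, and let $d>0$ be small. Replace each supporting line $y=f(x)$ by
$$y=-z+d^2f(x)\quad\text{in }\mathcal A,\qquad\qquad y=z+d^2f(x)\quad\text{in }\mathcal B.$$
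Define
$$L_i^\pm:\quad y=\pm d+a_i(z-d)+d^2b_i^\pm,$$
where the numbers $b_i^\pm$ are chosen below, independently of $d$.

The lines $L_i^-$ and $L_i^+$ are parallel, and distinct for small $d$. Write $h=f(1)$ for the old height of a line. As $d\to0$, the new intersections are as follows.

| Pair | $z$-coordinate of the intersection |
|---|---|
| $\mathcal A$ and $\mathcal B$ | $O(d^2)$ |
| $\mathcal A$ and $L_i^+$ | $-d(1-a_i)/(1+a_i)+O(d^2)$ |
| $\mathcal B$ and $L_i^-$ | $-d(1+a_i)/(1-a_i)+O(d^2)$ |
| $\mathcal A$ and $L_i^-$ | $d+d^2\lambda_i^-(h)+O(d^3)$ |
| $\mathcal B$ and $L_i^+$ | $d+d^2\lambda_i^+(h)+O(d^3)$ |
| new lines with different indices | $O(d)$ |

Here
$$\lambda_i^-(h)=\frac{h-b_i^-}{1+a_i},\qquad \lambda_i^+(h)=\frac{b_i^+-h}{1-a_i}.$$
In each of these two families of affine functions, the slopes strictly increase with $i$ and the intercepts can be chosen freely.

For $1\le j<m$, pick $t_j$ larger than the old heights of all $A_i$ with $i\le j$ and smaller than those of all $A_i$ with $i>j$. Set $b_1^-=0$, and choose $b_2^-,\dots,b_m^-$ successively so that $\lambda_j^-(t_j)=\lambda_{j+1}^-(t_j)$. At the height of $A_i$, the difference $\lambda_{j+1}^--\lambda_j^-$ is then positive for $j<i$ and negative for $j\ge i$. So $\lambda_i^-$ is the unique largest function at that height.

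End $A_i$ at $z=d+d^2\mu_i$, where $\mu_i$ is the average of the largest and second largest values at that height. By the table, for small $d$ the resulting leftward ray loses its intersection with $L_i^-$ and no other. Choose the $b_j^+$ and shorten the $B_i$ in the same way. This gives properties 1 and 2. No origin lies on another supporting line, since the new origins avoid all crossings and the old ones have $x<3/4$.

At $x=0$, the heights of $\mathcal A$ are $1+O(d^2)$ and those of $\mathcal B$ are $-1+O(d^2)$, in their old orders. The height of $L_i^\pm$ is $\frac{i}{2m}(1+d)\pm d+O(d^2)$. This gives property 3.

All requirements on $d$ are strict inequalities between rational functions of bounded degree, and they hold for all sufficiently small $d>0$. Their coefficients have bit size $\beta'=m^{O(1)}(\beta+\log(1/\delta))$. By Cauchy's root bound, they hold for an explicit $d=2^{-O(\beta')}$. ∎

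### 2.3 Representing the complement of $H$

Call a family of segments *clean* if any two members either are disjoint or cross at a single point interior to both. A *normalized* segment is the graph of an affine function $g_s$ over an interval $[c_s,c_s+1]$.

Let $F$ be the complement of $H$, and let $M=|V(F)|$.

**Lemma 5.** A ray representation of $F$ can be computed in polynomial time. Moreover, for every $\delta$, the graph $F$ has a clean representation by normalized segments with all $|c_s|\le\delta$. This representation has bit size $M^{O(1)}\log(1/\delta)$ and can be computed in time polynomial in $M$ and $\log(1/\delta)$.

*Proof.* Identify the indices $(t,v)$ with $[m]$, in order. Consider the lines
$$P_i:\ y=i(x-\tfrac12),\qquad P_i':\ y=i(x-\tfrac12)+\tfrac1{10}.$$
Their events lie in $[0.4,0.6]$, and their only disjoint pairs are $P_iP_i'$. The heights of the $P_i$ at $x=1$ increase with $i$. The heights of the $P_i'$ at $x=0$ decrease with $i$.

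Let $\mathcal A$ consist of a copy of $P_i,P_i'$ for each $u_i^-$ incident with a link. Let $\mathcal B$ consist of a copy of $P_i,P_i'$ for each $u_i^+$ incident with a link. Apply Lemma 4, shortening the lines $P_i$, and name the new lines $u_i^\pm$. The disjointness graph consists of the edges $u_i^-u_i^+$ and a pendant path $u_i^\pm,P_i,P_i'$ at each link endpoint.

Reflect this configuration by $x\mapsto1-x$ and call it $\mathcal U$. It consists of lines and rightward rays, and its events lie in $(-\delta,\delta)\cup[0.4,0.6]$. At $x=1$, its full lines appear from bottom to top as follows:

- the lines $P_i'$ belonging to the $u_i^+$, by decreasing $i$;
- the lines $u_1^-,u_1^+,\dots,u_m^-,u_m^+$;
- the lines $P_i'$ belonging to the $u_i^-$, by decreasing $i$.

Construct $\mathcal W$ in the same way for the $w$-vertices, and delete its unused lines $w^-_{q,v}$.

List the plus-links by decreasing index, then the cross edges by increasing index, then the minus-links by decreasing index. Each listed edge determines a full line in $\mathcal U$ and one in $\mathcal W$. For a cross edge, take its two endpoints. For a link, take the lines $P'$ ending the two pendant paths. Each kind of edge is an increasing matching, so in both configurations these lines are listed by increasing height at $x=1$.

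Apply Lemma 4 to $\mathcal U,\mathcal W$ with these lists. In the disjointness graph, each cross edge becomes a path with interior $L^-,L^+$. Each link becomes a path with interior $P,P',L^-,L^+,P',P$. Thus the disjointness graph is exactly $H$.

All events lie in $(-\delta,1+\delta)$. Cutting the remaining full lines at $x=-1$ therefore gives a ray representation of $F$.

For segments, note that rightward rays start within $\delta$ of $x=0$ and leftward rays start within $\delta$ of $x=1$. Keep the initial part of each ray of horizontal length $1+2\delta$. Restrict each full line to $[-\delta,1+\delta]$. No intersection is lost, the family is clean, and all left endpoints satisfy $|x|\le3\delta$. Rescale horizontally to normalize the segments. Running the construction with $\delta/4$ in place of $\delta$ gives the statement. ∎

### 2.4 Lexicographic powers

The lexicographic product $F'[F]$ has vertex set $V(F')\times V(F)$. Vertices $(s,t)$ and $(s',t')$ are adjacent if $ss'\in E(F')$, or if $s=s'$ and $tt'\in E(F)$. A clique in the product projects to a clique of $F'$ with a clique of $F$ in each fibre, and conversely. So $\omega(F'[F])=\omega(F')\omega(F)$. Write $F^{[k]}$ for the $k$-th power.

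**Lemma 6.** A representation of $F^{[k]}$ by unit segments with rational endpoints can be computed in time $M^{O(k)}$.

*Proof.* Suppose $F'$ has a clean normalized representation of bit size $\beta$. Moving endpoints by at most a suitable $\tau=2^{-O(\beta)}$ preserves every crossing and every disjointness. Indeed, a crossing is certified by the signs of four nonzero determinants, and disjoint segments have distance at least $2^{-O(\beta)}$.

Take the representation of $F$ from Lemma 5. For a segment $s$ of $F'$ and a segment $t$ of $F$, let $(s,t)$ be the graph of
$$x\longmapsto g_s(x)+\eta\,g_t(x-c_s)\qquad\text{over }[c_s+c_t,\ c_s+c_t+1].$$
Choose first $\delta=2^{-O(\beta)}$, and then $\eta=2^{-M^{O(1)}\beta}$, so that the endpoints of $(s,t)$ are within $\tau$ of those of $s$.

For $s\ne s'$, the segments $(s,t)$ and $(s',t')$ cross if $s$ and $s'$ cross, and are disjoint otherwise. For fixed $s$, the segments $(s,t)$ form an invertible affine image of the representation of $F$. We have obtained a clean normalized representation of $F'[F]$ of bit size $M^{O(1)}\beta$. Iteration gives one of $F^{[k]}$ of bit size $M^{O(k)}$.

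It remains to obtain Euclidean length one. Suppose a segment has left endpoint $(c,e)$ and slope $a$. For a common small $\lambda>0$, put $\theta=\lambda a/2$. Replace the segment by the one that starts at $(c,\lambda e)$ and has the unit displacement vector
$$\left(\frac{1-\theta^2}{1+\theta^2},\ \frac{2\theta}{1+\theta^2}\right).$$
After vertical stretching by $1/\lambda$, these segments converge to the original ones as $\lambda\to0$. So some $\lambda=2^{-M^{O(k)}}$ preserves the intersection graph. ∎

**Proof of Theorem 1.** Take a formula with $N$ clauses. Theorem 3 and (1) give a graph $F$ with $M\le N^C$ vertices and an integer $T'=T+T_0$, where $T_0=O(T)$. If the formula is satisfiable, then $\omega(F)=T'$. Otherwise $\omega(F)\le(1-\gamma)T'$, for a constant $\gamma>0$. Lemma 5 now gives (c).

The gap for $F^{[k]}$ is $(1-\gamma)^{-k}>2^{\gamma k}$. Lemma 6 with constant $k$ gives (a).

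For (b), take $k=\lceil N^{1/4}\rceil$ and $n=M^k$. Then $\log\log n\ge\log k\ge(\log M)/(4C)$, so the gap exceeds
$$2^{\gamma k}=n^{\gamma/\log M}\ge n^{\gamma/(4C\log\log n)}.$$
A formula on $\nu$ variables has $N=O(\nu^3)$ distinct clauses. A polynomial-time algorithm with the displayed ratio would decide it in time $M^{O(k)}=2^{O(\nu^{3/4}\log\nu)}$, contradicting ETH. ∎

**A by-product.** The hardness bounds in (a) and (b) also hold for Independent Set on graphs given with a contraction sequence of some fixed width.

To see this, note that the 1-entries of the adjacency matrix of a $q$-monotone graph form $2q$ increasing sequences. Each sequence meets at most $2t-1$ cells of a $t\times t$ division, so the matrix has no $4q$-grid minor. By the grid theorem of [TW1], a contraction sequence of bounded width can be computed in polynomial time. Such sequences extend to lexicographic powers with the same width [TW3], and the calculation above applies.

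For Independent Set, this answers the questions in [BDD] about the tight exponent and about excluding a PTAS under P ≠ NP. The width here is a large constant, whereas it is 4 in [BDD].

## 3. Proof of Theorem 3

We follow the composition pattern of [AS, ALMSS], while forcing every query to be a coordinatewise shift. Such shifts can then be turned into increasing maps. Distances between strings or functions are relative Hamming distances.

We use four published results.

**PCP theorem** [AS, ALMSS]. 3-SAT has a polynomial-time nonadaptive verifier with logarithmic randomness, constantly many bit queries, perfect completeness and soundness $1/2$.

**PCPs of proximity** [BGHSV, Di]. Fix $\theta>0$. From a circuit of size $s$ one can construct in polynomial time a nonadaptive verifier using $O(\log s)$ random bits and $O_\theta(1)$ bit queries to an input and to a proof of length $s^{O(1)}$. A satisfying input has a proof that is always accepted. An input at distance at least $\theta$ from every satisfying input is rejected with probability at least $1/2$, whatever the proof.

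**Low-degree test** [FS]. There is a constant $C_0\ge10$ such that the following holds for primes $p\ge C_0d$. Let $f:\mathbb F_p^m\to\mathbb F_p$, and let $W_{h,\xi}$ $(h,\xi\in\mathbb F_p^m)$ be univariate polynomials of degree at most $d$. If
$$\Pr_{h,\xi,t}[W_{h,\xi}(t)\ne f(\xi+th)]\le\rho\le1/10,$$
then $f$ is within distance $2\rho$ of a polynomial of total degree at most $d$.

**Monotone expanders** [BY]. There are constants $d_0,\eta_0>0$ such that, for every sufficiently large $m$, one can construct in polynomial time strictly increasing partial maps $\psi_1,\dots,\psi_{d_0}$ on $[m]$ with $|\bigcup_i\psi_i(A)|\ge(1+\eta_0)|A|$ whenever $|A|\le m/2$.

### 3.1 Triangular tests

Let $\Omega=\mathbb Z_{n_1}\times\dots\times\mathbb Z_{n_R}$. A map $\pi:\Omega\to\Omega$ is *triangular* if
$$\pi(x)_i=x_i+\phi_i(x_1,\dots,x_{i-1})$$
for some functions $\phi_i$. Every triangular map is a bijection.

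A *test* of depth $R$, width $b$ and arity $k$ consists of such a domain $\Omega$, a seed set $Y$, triangular maps $\pi_{y,1},\dots,\pi_{y,k}$ for each $y\in Y$, and predicates $P_{y,x}$. Given an assignment $w:\Omega\to\{0,1\}^b$, it chooses $(y,x)\in Y\times\Omega$ uniformly and checks
$$P_{y,x}\bigl(w(\pi_{y,1}x),\dots,w(\pi_{y,k}x)\bigr).$$
The arity is always a constant. Maps are given by tables, and predicates by circuits of size polynomial in $b$. When $Y$ is used as a coordinate of a domain, we identify it with $\mathbb Z_{|Y|}$.

Let $\operatorname{rej}$ be the minimum rejection probability over all assignments. A test is *local* if $P_{y,x}$ reads only one bit of its $j$-th argument, at a position $i_j(y,x)$, for each $j$.

A transformation of tests is *faithful* if it preserves $\operatorname{rej}=0$, decreases $\operatorname{rej}$ by at most a constant factor, and keeps the arity constant.

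**Lemma 7.** A local test of width $b$ can be faithfully transformed, in polynomial time, into a test of width $(\log b)^{O(1)}$. The depth increases by $O(\log b/\log\log b)$.

*Proof.* Pad so that $b\ge16$. Put
$$s=\lceil\log b\rceil,\qquad m=1+\lceil\log b/\log s\rceil,\qquad d=ms.$$
Choose a prime $p\in[C_0d,2C_0d]$. Then $p^m=b^{O(1)}$. Fix distinct vectors $v_1,\dots,v_b\in\{1\}\times\{0,\dots,s-1\}^{m-1}$.

For each $a\in\{0,1\}^b$, interpolation and homogenization give a homogeneous polynomial $g_a$ of degree $d$ over $\mathbb F_p$ with $g_a(v_i)=a_i$ for all $i$. For any polynomial $g$ of degree at most $d$, write $g^{\rm top}$ for its degree-$d$ part. The coefficient of $t^d$ in $g(\xi+th)$ is $g^{\rm top}(h)$. Thus bit $a_i$ can be read from the restriction of $g_a$ to *any* line with direction $v_i$.

The new domain is $Y\times\Omega\times\mathbb F_p^m\times\mathbb F_p^m$, with points $(y,x,h,\xi)$. Each symbol holds a field element $f$ and univariate polynomials $W_0,\dots,W_k$ of degree at most $d$. Put $\pi_{y,0}=\mathrm{id}$, $h_0=h$, and $h_j=v_{i_j(y,x)}$ for $j\ge1$.

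With seed $(z,z',t)\in Y\times\mathbb F_p^m\times\mathbb F_p$, read the polynomials stored at $(y,x,h,\xi)$ and check:

1. $W_j(t)=f(y+z,\ \pi_{y,j}x,\ h+z',\ \xi+th_j)$ for $0\le j\le k$.
2. The coefficients of $t^d$ in $W_1,\dots,W_k$ are bits accepted by $P_{y,x}$.

All query maps are triangular. If $w$ is always accepted by the old test, set $f(y,x,h,\xi)=g_{w(x)}(\xi)$ and $W_j(t)=g_{w(\pi_{y,j}x)}(\xi+th_j)$. Then all checks pass.

Conversely, suppose an assignment is rejected with probability $\rho$. The pair $(y',h')=(y+z,h+z')$ is independent of $(y,x,h,\xi,t)$. Fix a value of this pair for which the conditional rejection probability is at most $\rho$, and write $f_x(\xi)=f(y',x,h',\xi)$.

Put $\theta=1/(10k)$. Call $x$ *good* if $f_x$ is within distance $\theta$ of a polynomial $\hat g_x$ of degree at most $d$. If $x$ is not good, then for every $y$ the check for $j=0$ fails with probability at least $\theta/2$, by the low-degree test. So at most a $2\rho/\theta$ fraction of points are not good.

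Define $w(x)_i=\hat g_x^{\rm top}(v_i)$ if $x$ is good and this value is a bit, and $w(x)_i=0$ otherwise. Suppose the old test rejects $w$ at $(y,x)$ and that $\pi_{y,1}x,\dots,\pi_{y,k}x$ are good.

For each $(h,\xi)$, either check 2 fails, or some $W_j$ with $j\ge1$ differs from the polynomial $t\mapsto\hat g_{\pi_{y,j}x}(\xi+th_j)$. In the second case, their values differ for at least a $1-d/p$ fraction of the $t$. Each point $\xi+th_j$ is uniform. Hence the probability that $f_{\pi_{y,j}x}$ and $\hat g_{\pi_{y,j}x}$ differ at that point for some $j\ge1$ is at most $k\theta$. The new test therefore rejects with conditional probability at least $1-d/p-k\theta\ge1/2$.

Since the $\pi_{y,j}$ are bijections, the old test rejects $w$ with probability at most $2\rho+2k\rho/\theta$. ∎

**Lemma 8.** A test of width $b\ge2$ can be faithfully transformed, in polynomial time, into a local test of width $b^{O(1)}$. The depth increases by one.

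*Proof.* Take an explicit binary linear code $E$ for $b$-bit messages, with polynomial length and constant relative distance $\Delta$. For each $(y,x)$, form a circuit accepting exactly the tuples $(E(a_1),\dots,E(a_k))$ such that $P_{y,x}(a_1,\dots,a_k)$ holds. Take its PCP of proximity with $\theta=\Delta/(2k)$. Pad these verifiers to have a common randomness length, proof length and number $k_0$ of queries.

The new domain is $Y\times\Omega$. The symbol at $(y,x)$ holds a string $U(y,x)$, intended to be $E(w(x))$, and a proof $\Pi(y,x)$. A seed consists of $z\in Y$ and the verifier's random bits. Run the verifier for $(y,x)$ on the input
$$\bigl(U(y+z,\pi_{y,j}x)\bigr)_{j=1}^k$$
and the proof $\Pi(y,x)$.

The identity and the $k$ maps $(y,x)\mapsto(y+z,\pi_{y,j}x)$ are triangular. List each of them $k_0$ times, using dummy bit queries where needed. This makes the test local. The intended assignment shows that $\operatorname{rej}=0$ is preserved.

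For soundness, condition on $y'=y+z$, which is independent of $(y,x)$. Let $w(x)$ be a message whose codeword is nearest to $U(y',x)$. If $(y,x)$ rejects $w$, then the displayed input has distance at least $\Delta/(2k)$ from every satisfying input. The new test then rejects with probability at least $1/2$. ∎

**Lemma 9.** A local test of width $b$ can be faithfully transformed into a test of width one, in time polynomial in its size and $2^b$. The depth increases by $b$.

*Proof.* Use the domain $\Omega\times\mathbb F_2^b$, with intended assignment $f(x,\xi)=\langle w(x),\xi\rangle$. With seed $(y,h,h')\in Y\times\mathbb F_2^b\times\mathbb F_2^b$, check that
$$f(x,\xi)+f(x,\xi+h)+f(x,\xi+h')+f(x,\xi+h+h')=0.$$
Also check that $P_{y,x}$ accepts the bits
$$f(\pi_{y,j}x,\ \xi+e_{i_j(y,x)})+f(\pi_{y,j}x,\ \xi),\qquad 1\le j\le k,$$
where $e_i$ is the $i$-th unit vector. These queries are triangular, and $\operatorname{rej}=0$ is preserved.

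Suppose $f$ is rejected with probability $\rho$, and put $\theta=1/(10k)$. For fixed $x$, let $\Phi=(-1)^{f(x,\cdot)}$. The first check passes with probability $\frac12+\frac12\sum_a\widehat\Phi(a)^4$. If $f(x,\cdot)$ has distance more than $\theta$ from all affine functions, then every $|\widehat\Phi(a)|\le1-2\theta$. By Parseval's identity, the check then fails with probability at least $\theta$. Such exceptional $x$ form at most a $\rho/\theta$ fraction.

Let $w(x)$ be the linear part of an affine function nearest to $f(x,\cdot)$. If no $\pi_{y,j}x$ is exceptional, the second check reads the correct bits of $w$ with probability at least $1-2k\theta\ge1/2$. So the old test rejects $w$ with probability at most $2\rho+k\rho/\theta$. ∎

For a formula with $N$ clauses, the PCP theorem gives a local test of width $N^{O(1)}$ on a one-point domain. Its single symbol is the whole proof. Apply Lemmas 7, 8, 7, 8 and 9, in this order.

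Before the last step the width is $(\log\log N)^{O(1)}$, so the total time is polynomial. We obtain a test of width one, constant arity $k$ and depth
$$R=O(\log N/\log\log N). \tag{2}$$
It has $\operatorname{rej}=0$ if the formula is satisfiable. Otherwise $\operatorname{rej}\ge\rho_0$, for a constant $\rho_0>0$.

### 3.2 From triangular maps to increasing maps

Triangular maps fail to preserve lexicographic order only because of wrap-around. We remove wrap-around by passing to larger boxes of integers.

Put $\ell=2R$ and $L=2R^2$. Order the boxes
$$D=\prod_{i=1}^R\{0,\dots,Ln_i-1\},\qquad V=\prod_{i=1}^R\{0,\dots,(L+\ell)n_i-1\}$$
lexicographically. Then $|V|/|D|=(1+1/R)^R<3$. Write a point $u$ as $u_i=c_in_i+x_i$, with *residue* $x\in\Omega$ and *quotient* $c$.

For a triangular map $\pi$, regard its shifts $\phi_i$ as integers in $[0,n_i)$. For $z\in\{0,\dots,\ell-1\}^R$, define $\pi^z:D\to V$ by
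$$\pi^z(u)_i=u_i+\phi_i(x_1,\dots,x_{i-1})+n_iz_i.$$
This map is strictly increasing. Indeed, two points that first differ in coordinate $i$ receive the same shifts in coordinates $1,\dots,i$.

Consider the following check of an assignment $\tilde w:V\to\{0,1\}$. Choose $u\in D$ and a seed $\sigma=(y,z^1,\dots,z^k)$ uniformly. Apply $P_{y,x}$ to the bits at the points
$$\tau_{\sigma,j}(u):=\pi_{y,j}^{z^j}(u),\qquad 1\le j\le k.$$
Let $\Sigma$ be the set of these seeds. By (2), $R^{O(R)}=N^{O(1)}$, so $V$ and $\Sigma$ have polynomial size. If the formula is satisfiable, the periodic extension of an accepting assignment is always accepted.

Suppose the formula is unsatisfiable. Fix $\tilde w$ and the quotient $c$ of $u$. Let $w_c(x)$ be a majority value of $\tilde w$ among the points with residue $x$ and quotient in $c+\{1,\dots,\ell-1\}^R$.

Given $y$ and $x$, the $j$-th query has residue $\pi_{y,j}x$ and quotient $c+e+z^j$, for a fixed carry vector $e\in\{0,1\}^R$. It hits each quotient in $c+\{1,\dots,\ell-1\}^R$ with probability $\ell^{-R}$. It therefore returns $w_c(\pi_{y,j}x)$ with probability at least
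$$\tfrac12(1-1/\ell)^R\ge\tfrac14.$$
These $k$ events are independent. Since $w_c$ is rejected with probability at least $\rho_0$, the assignment $\tilde w$ is rejected with probability at least $\rho_1=4^{-k}\rho_0$.

### 3.3 The graph

We use expander replacement [PY], followed by the standard graph of accepting local assignments [FGLSS].

Order $\Sigma$ arbitrarily and put a monotone expander on it, first repeating all seeds equally often if $\Sigma$ is too small. Create a Boolean variable for each $(\sigma,v)\in\Sigma\times V$. Impose the following $1+d_0$ families of constraints.

- For $(\sigma,u)\in\Sigma\times D$, impose the predicate of Section 3.2 on the variables $(\sigma,\tau_{\sigma,j}(u))$.
- For each expander map $\psi$, require $(\sigma,v)$ and $(\psi(\sigma),v)$ to be equal whenever $\psi(\sigma)$ is defined. Index this constraint by $(\sigma,v)$.

In lexicographic order, the map from a constraint to its $j$-th variable is strictly increasing within each family. Each variable occurs in at most $k+2d_0$ constraints. Let $T$ be the number of variables plus the number of constraints, so that $T=\Theta(|\Sigma||D|)$.

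If the formula is satisfiable, all constraints can be satisfied. Suppose it is not, and take any assignment. Let $\tilde w(v)$ be a majority value of the variables $(\sigma,v)$, and let $B$ count all variables that disagree with their majority value. By expansion, at least $\eta_0B$ equalities fail. At least $\rho_1|\Sigma||D|-kB$ constraints of the first family fail. Whatever $B$ is, $\Omega(T)$ constraints fail.

Build $G$ from $T$ cliques. Each variable has a clique of two vertices, one for each value. Each constraint has a clique with one vertex for each accepted tuple of bits; this clique may be empty. Join each tuple vertex to the variable vertices that contradict it. Then $|V(G)|=O(T)$.

A satisfying assignment gives an independent set of size $T$. Conversely, take an independent set of size $T-g$. Read an assignment from its variable vertices, filling in missing values arbitrarily. A constraint is satisfied whenever the set meets its clique and the cliques of all its variables. So at most $(k+2d_0)g$ constraints fail, and $g=\Omega(T)$ in the unsatisfiable case.

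Finally, define the *type* of a variable vertex to be its bit, and the type of a constraint vertex to be its family and tuple. There are constantly many types. Order the vertices first by type and then by index. The edges between any two types form constantly many increasing matchings, and there are no edges within a type. Hence $G$ is $O(1)$-monotone. This proves Theorem 3. ∎

## 4. The approximation algorithm

We show that a constant fraction of any clique splits into small groups, enclosed in simple ranges that cross one another completely. A dynamic program then searches for such splits. As in the twin-width algorithm of [BBDW], the ratio comes from losing a constant factor for each polylogarithmic reduction in size.

We use two standard facts about $m$ lines in the plane.

- If the slopes are distinct, the unbounded cells of the arrangement have at most $Zm$ edges in total, for an absolute constant $Z\ge1$. This is the zone theorem [CGL], applied to two distant vertical lines.
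- For $Q\ge1$, any triangle can be subdivided in polynomial time into $O(Q^2)$ triangles whose interiors each meet at most $m/Q$ of the lines. This is the cutting lemma [Ch].

### 4.1 Preprocessing and ranges

After a shear, no segment is vertical. The $x$-projections of a clique share a point $x_0$, which can be taken to be the abscissa of an endpoint. Try all choices of $x_0$, keeping only the segments that meet the line $x=x_0$.

Extend these segments slightly at both ends. Then tilt them slightly about their points on $x=x_0$ to make all slopes distinct. Disjoint pairs stay disjoint, and non-collinear intersecting pairs cross. Collinear pairs share their point on $x=x_0$, so they also cross. Polynomial precision suffices, as in Lemma 6.

We may therefore assume that the input $S$ is clean and has distinct slopes. Write $\ell_s$ for the supporting line of $s$.

Each segment has three *features* in $\mathbb R^2$: its left endpoint, its right endpoint, and the pair $(a,b)$ for which $\ell_s$ is $y=ax+b$. A *condition* is the subset of $S$ obtained by requiring one of the features to lie in a given half-plane. Since $S$ is finite, the boundary can always be taken non-vertical and disjoint from the features. There are $O(n^2)$ conditions, and they are closed under complement.

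A *$j$-set* is an intersection of at most $j$ conditions. A *range* is a 9-set. There are polynomially many ranges, they can be listed in polynomial time, and $S$ is one of them. Moreover:
$$\text{every $j$-set is a union of at most $(j+1)^3$ ranges.} \tag{3}$$
To see this, intersect the half-planes in each feature plane with a triangle containing all features. Triangulate the resulting polygon into at most $j+1$ triangles. Then choose one triangle in each of the three planes.

Call two subsets of $S$ *joined* if they are disjoint and every segment of one intersects every segment of the other.

### 4.2 Splitting a clique

**Lemma 10.** There is an absolute integer constant $c$ with the following property. Let $r\ge64$, and let $K\subseteq S$ be a clique of size $k\ge2r$. Then there are at most $r$ pairwise joined $c$-sets $B_i$, and subsets $K_i\subseteq K\cap B_i$, such that
$$|K_i|\le4k/r\qquad\text{and}\qquad\sum_i|K_i|\ge k/c.$$

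*Proof.* We use random sampling in the style of Clarkson and Shor [CS].

For an $r$-subset $X\subseteq K$, let its supporting lines be $\ell_1,\dots,\ell_r$, with slopes $a_1<\dots<a_r$. For $1\le i<r$, put $I_i=(a_i,a_{i+1})$. Let $C_i^+$ be the open cell above $\ell_1,\dots,\ell_i$ and below the other sample lines. Let $C_i^-$ be the cell with all these sides reversed.

These cells are unbounded. The recession cone of $C_i^+$ is spanned by $(1,a_i)$ and $(1,a_{i+1})$, and that of $C_i^-$ is its negative. A segment of $K$ with slope in $I_i$ crosses all sample segments. Its right endpoint therefore lies in $C_i^+$ and its left endpoint in $C_i^-$.

*Step 1: choosing the sample.* For $s\in K\setminus X$, let $d(s)$ be the number of cells $C_i^\pm$ met by $\ell_s$. Rank $K$ by slope. Let $g(s)$ be the rank of $s$ minus the largest smaller rank in $X$, taking the latter to be zero if there is none.

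Choose $X$ uniformly, and then $s\in K\setminus X$ uniformly. Conditional on $X\cup\{s\}$, the segment $s$ is uniform in that set. Each cell counted by $d(s)$ gives a distinct edge on $\ell_s$ bounding an unbounded cell in the arrangement of $X\cup\{s\}$. Thus $\mathbb E\,d(s)\le Z$. The successive rank gaps in $X\cup\{s\}$ sum to at most $k$, so $\mathbb E\,g(s)\le k/r$.

Call $s$ *good* if $d(s)\le4Z$ and $g(s)\le4k/r$. By Markov's inequality, some $X$ has at least $(k-r)/2\ge k/4$ good segments. Fix this $X$. Each of the $r+1$ intervals between sample slopes contains at most $4k/r$ good segments. Discarding the two unbounded intervals leaves at least $k/8$.

*Step 2: removing interference.* Put each index of $[r-1]$ into a set $J$ independently with probability $1/(8Z)$. For $i\in J$, let $B_i$ consist of all $s\in S$ such that:

- the slope of $s$ lies in $I_i$;
- its left and right endpoints lie in $C_i^-$ and $C_i^+$, respectively;
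- $\ell_s$ misses $C_j^-$ and $C_j^+$ for every $j\in J\setminus\{i\}$.

Each remaining good segment lies in some $B_i$ with probability at least $\frac1{8Z}\cdot\frac12$. Fix $J$ so that at least $k/(128Z)$ of them do. Let $K_i$ be the set of good segments in $B_i$.

The sets $B_i$ are pairwise joined. Take $s\in B_i$ and $t\in B_j$ with $i<j$. The line $\ell_s$ misses both cells $C_j^\pm$ and has slope less than $a_j$. By the description of the recession cones, $C_j^+$ lies above $\ell_s$ and $C_j^-$ lies below it. So $\ell_s$ separates the endpoints of $t$. Symmetrically, $\ell_t$ separates the endpoints of $s$. Hence $s$ and $t$ cross.

*Step 3: bounding the description.* The first two requirements in the definition of $B_i$ use $O(r)$ conditions in total over all $i$, by the zone theorem.

For the third requirement, consider a line $y=ax+b$. If $a<a_j$, it misses $C_j^+$ exactly when
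$$b\le y_v-ax_v\qquad\text{for every vertex }(x_v,y_v)\text{ of }C_j^+.$$
If $a>a_{j+1}$, the inequality is reversed. For $C_j^-$, the two inequalities are interchanged.

Over all $j\in J$, these requirements compare $b$ with four envelopes, one for each of the four cases. Each is the upper or lower envelope of $O(r)$ affine functions of $a$, defined on half-lines pointing in a common direction.

Between two such functions, with ties broken consistently, the preferred one changes at most twice: once when the second becomes defined, and once when they cross. The pieces of each envelope thus form a Davenport–Schinzel sequence of order two, which has length $O(r)$.

Over $I_i$, each function is either defined everywhere or nowhere. Only the functions appearing on an envelope over $I_i$ are needed to define $B_i$. Consequently, all the $B_i$ together can be defined with at most $Z'r$ conditions, for an absolute constant $Z'$.

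Discard each $B_i$ that needs more than $c$ conditions. There are at most $Z'r/c$ such sets, containing at most $4Z'k/c$ good segments. For sufficiently large $c$, at least $k/(256Z)\ge k/c$ good segments remain. ∎

Trying all choices of the $B_i$ would take time $n^{O(r)}$. The next lemma supplies a much shorter list of approximate conditions.

**Lemma 11.** Given $R\subseteq S$ and $Q\ge1$, one can compute in polynomial time a list $\mathcal L_R$ of $O(Q^2)$ 3-sets such that every condition $h$ has some $h^\circ\in\mathcal L_R$ with
$$h^\circ\subseteq h\qquad\text{and}\qquad|R\cap(h\setminus h^\circ)|\le|R|/Q.$$

*Proof.* Treat each feature separately, and regard non-vertical lines as points of the dual plane. For $s\in R$, the lines through the feature of $s$ form a dual line. Take a large triangle whose interior contains a representing boundary line for every condition. Apply the cutting lemma inside it to the $|R|$ dual lines.

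The vertices of a cutting triangle correspond to three lines $\lambda_1,\lambda_2,\lambda_3$. Put two sets into $\mathcal L_R$: the segments whose feature is on or above all three lines, and those whose feature is on or below all three.

Suppose $h$ is the condition "above $\lambda$"; the other case is symmetric. We may assume that $\lambda$ avoids all features and lies in the interior of a cutting triangle. Let $h^\circ$ be the first set for that triangle. Since $\lambda$ is a convex combination of the $\lambda_j$, we have $h^\circ\subseteq h$.

If $s\in R\cap(h\setminus h^\circ)$, its feature is strictly above $\lambda$ and strictly below some $\lambda_j$. Its dual line therefore meets the interior of the triangle. There are at most $|R|/Q$ such segments. ∎

### 4.3 The dynamic program

Put $c_1=6\cdot12^3c^2$ and $c_2=(10+3c)^3$. Define $r$, $\varepsilon$ and $Q$ by
$$r=\lceil\sqrt{\log n}\,\rceil,\qquad(r/4)^\varepsilon=2cc_2,\qquad Q=\lceil(c_1r)^{1/\varepsilon}\rceil.$$
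Then $\varepsilon=\Theta(1/\log\log n)$ and $\log Q=O(\log^2r)$. Inputs of bounded size are solved exactly, so we may assume $r>\max(64,8c)$ and $\varepsilon<1$.

Process the nonempty ranges $R$ by increasing size. Store as $\operatorname{Sol}(R)$ the largest of the following cliques.

1. A single segment of $R$.
2. A clique $\operatorname{Sol}(R')$ for a nonempty range $R'\subsetneq R$.
3. A union formed as follows. Choose pairwise joined nonempty sets $A_1,\dots,A_j$ with $2\le j\le r$, each the intersection of $R$ with at most $c$ members of $\mathcal L_R$. For each $i$, take the largest $\operatorname{Sol}(R_i)$ over nonempty ranges $R_i\subseteq A_i$. Take the union of these cliques.

In option 3, each $A_i$ is a proper subset of $R$, so the required entries are already known. The number of choices is
$$(O(Q^2))^{cr}=2^{O(r\log^2r)}=n^{o(1)}.$$
Each choice is checked in polynomial time. The algorithm therefore runs in polynomial time.

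**Lemma 12.** If a range $R$ contains a clique $K$ of size $k\ge1$, then
$$|\operatorname{Sol}(R)|\ge\Lambda:=\frac{k^{1-\varepsilon}}{2r\,|R|^\varepsilon}.$$

*Proof.* We use induction on $|R|$. If $k<2r$, option 1 suffices. Otherwise take $B_i$ and $K_i$ from Lemma 10. The $B_i$ are defined by at most $cr$ conditions in total. For each such condition $h$, take $h^\circ$ from Lemma 11.

*Case 1: some $h\setminus h^\circ$ contains at least $k/(2c^2r)$ members of $K$.*

The set $R\cap(h\setminus h^\circ)$ is a union of at most three 11-sets. By (3), it contains a range $R'$ with $|K\cap R'|\ge k/(c_1r)$. Also $|R'|\le|R|/Q<|R|$. Option 2 and induction give
$$|\operatorname{Sol}(R)|\ge\frac{(k/(c_1r))^{1-\varepsilon}}{2r\,(|R|/Q)^\varepsilon}\ge\frac{Q^\varepsilon}{c_1r}\,\Lambda\ge\Lambda.$$

*Case 2: there is no such condition.*

Let $A_i$ be the intersection of $R$ with the sets $h^\circ$ for the conditions defining $B_i$. Then $A_i\subseteq B_i$, so the $A_i$ are pairwise joined. Moreover,
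$$\sum_i|K_i\cap A_i|\ge\frac kc-cr\cdot\frac{k}{2c^2r}=\frac k{2c}.$$
Discard the indices with $K_i\cap A_i=\varnothing$. At least two indices remain, because $|K_i|\le4k/r<k/(2c)$.

Each $A_i$ is a $(9+3c)$-set. By (3), it contains a range $R_i$ such that $k_i:=|K_i\cap R_i|$ is at least $|K_i\cap A_i|/c_2$. Thus $\sum_i k_i\ge k/(2cc_2)$ and $k_i\le4k/r$. Option 3 and induction give
$$|\operatorname{Sol}(R)|\ge\sum_i\frac{k_i^{1-\varepsilon}}{2r\,|R|^\varepsilon}\ge\frac{(4k/r)^{-\varepsilon}}{2r\,|R|^\varepsilon}\cdot\frac{k}{2cc_2}=\frac{(r/4)^\varepsilon}{2cc_2}\,\Lambda=\Lambda.\qquad∎$$

**Proof of Theorem 2.** Apply Lemma 12 to $R=S$ and a maximum clique. The approximation ratio is at most $2r\,n^{2\varepsilon}=n^{O(1/\log\log n)}$. ∎
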